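\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{problem}[thm]{Problem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\HD}{\operatorname{HD}}

\begin{document}

\title{Area and dimension of Julia sets of critical circle maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Whether a postcritical set attracts a set of positive measure depends on a competition between orbits that land at a deep scale and orbits that escape from it.

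We show that for critical circle maps this competition ends in a tie. For an analytic circle homeomorphism with one critical point and any irrational rotation number, almost every point leaves a fixed complex neighborhood of the circle. If the map is rational and its other critical points tend to attracting cycles, then its Julia set has zero area and Hausdorff dimension two. This covers the cubic Blaschke products $e^{2\pi i\theta}w^2(w-3)/(1-3w)$ with irrational rotation number, including the golden mean.

The proof uses no computer estimates. It rests on the invariance of the hyperbolic area $dx\,dy/y^2$ under odd powers.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Wild attractors in Julia sets}
Let $F$ be a rational map of degree at least two, $J(F)$ its Julia set, and $P(F)$ the closure of the forward orbits of its critical values. The study of the area of $J(F)$ starts from the following fact, see \cite{Lyu} and \cite[Theorem 3.9]{McM94}.

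\begin{thm}[Lyubich]\label{lyubich}
If $J(F)\ne\widehat\C$, then the spherical distance from $F^k(z)$ to $P(F)$ tends to zero for almost every $z\in J(F)$.
\end{thm}

A topologically generic orbit in $J(F)$ is dense. So if a proper closed subset of $J(F)$ attracts a set of positive area, it is a complex counterpart of the \emph{wild attractors} found for interval maps in \cite{BKNS}.

We study the case where this subset is a circle with irrational dynamics. The basic example is the family
\begin{equation}\label{blaschke}
F_\theta(w)=e^{2\pi i\theta}w^2\,\frac{w-3}{1-3w},\qquad \theta\in\R .
\end{equation}
Each $F_\theta$ is a homeomorphism of the unit circle with a cubic critical point at $1$. The other critical points, $0$ and $\infty$, are fixed. Every irrational rotation number occurs in the family.

Deleting the open unit disk and all its preimages from $J(F_\theta)$ gives the Douady--Ghys model of a quadratic Siegel Julia set. For rotation numbers of bounded type, the model has zero area by Petersen \cite{Pet}, and dimension less than two by McMullen \cite{McM98}. Both arguments use the deleted disk as a hole that is visible at all scales.

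The full Julia set has no such hole. For bounded type, de Faria and de Melo \cite{FM2} showed that the critical point is a deep point, so that magnifications of the Julia set fill the plane. This is the same obstacle as for Feigenbaum maps. Absence of invariant line fields, which is weaker than zero area, is known for bounded type, see \cite{FM2} and Lim \cite{Lim}. To our knowledge, neither the area nor the dimension of $J(F_\theta)$ has been determined for any rotation number of bounded type.

\subsection{Renormalization for critical circle maps}\label{real}
Let $\T=\R/\Z\subset\C/\Z$. In this paper a \emph{critical circle map} is an orientation-preserving real-analytic homeomorphism $f$ of $\T$ with irrational rotation number and exactly one critical point, placed at $0$. Its local degree $\ell\ge3$ is odd. We also write $f$ for the holomorphic extension to a neighborhood of $\T$.

Let $q_n$ be the denominators of the convergents of the rotation number, and let $x_k=f^k(0)$. Denote by $I_n$ the short arc between $0$ and $x_{q_n}$, and put
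$$J_n=I_n\cup I_{n+1},\qquad s_n=|I_n| .$$
The $n$-th renormalization of $f$ is the rescaled first return map to $J_n$. This return map equals $f^{q_{n+1}}$ on $I_n$ and $f^{q_n}$ on $I_{n+1}$. The points $x_k$, $0\le k<q_n+q_{n+1}$, define the \emph{dynamical partition} $\cP_n$. Its atoms are $f^k(I_n)$, $0\le k<q_{n+1}$, and $f^k(I_{n+1})$, $0\le k<q_n$.

We need only the following facts about the real dynamics.

\begin{thm}[Real bounds]\label{realbounds}
Every orbit of a critical circle map $f$ is dense in $\T$. Moreover, there is $C=C(f)$ such that for all large $n$:
\begin{itemize}
\item[(a)] $|I|\le C|I'|$ for any two adjacent atoms $I,I'$ of $\cP_n$;
\item[(b)] $Df^k(x)\le C\,|f^k(I_n)|/|I_n|$ for $x\in I_n$ and $0\le k\le q_{n+1}$.
\end{itemize}
\end{thm}

Density of orbits is due to Yoccoz \cite{Yoc}. Part (a) is due to Herman and \'Swi\k{a}tek \cite{Her,Sw}. For (a) and (b) in this form see \cite{FM1,EFG}.

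\subsection{Avila--Lyubich trichotomy}
Avila and Lyubich \cite{AL08} attached two numbers to the $n$-th level of a Feigenbaum map: the probability $\eta_n$ of landing at that level, and the probability $\zeta_n$ of escaping from it. For stationary combinatorics they obtained three cases. In the \emph{lean} case the Julia set has dimension less than two. In the \emph{black hole} case it has positive area. In the borderline \emph{balanced} case it has zero area and dimension two.

Black holes exist \cite{AL22}. The period doubling quadratic polynomial is lean by a computer-assisted proof \cite{DS}; see also \cite{Zh} for zero area in the quartic Fibonacci case. Levin and \'Swi\k{a}tek \cite{LS} express the alternative through the sign of a drift, computed from an invariant density.

Our starting point is the following real version of the trichotomy \cite{DG}.

\begin{thm}[Dudko--Gaidashev]\label{DGthm}
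Consider a period two point of Fibonacci renormalization of degree $d>2$, with landing and escape probabilities $\eta_n$ and $\zeta_n$. If $\eta_n/\zeta_n$ exceeds a computable constant for one $n$, then there is a wild attractor. If $\eta_n/\zeta_n$ is bounded above, then there is none.
\end{thm}

The comparison of $\eta_n$ with $\zeta_n$ is made in \cite{DG} by computer, and it is pointed out there that the balanced case cannot be certified by such a finite check. We carry the comparison over to critical circle maps, where it follows from an identity.

\section{Balance for critical circle maps: Statement of the main results}

We write $z=x+iy$ and $A_r=\{z\in\C/\Z:|y|<r\}$.

\begin{thmA}{\it (\underline{No wild attractor on the circle}.)}
For every critical circle map $f$ there is $\eps>0$ such that almost every point of $A_\eps$ leaves $A_\eps$ under iteration. In particular, the set of points whose orbits converge to $\T$ has zero area.
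\end{thmA}

This statement is local. It applies, for instance, to the maps $z+\theta-\frac1{2\pi}\sin2\pi z$ with irrational rotation number.

The \emph{hyperbolic dimension} $\HD_{\rm hyp}(F)$ is the supremum of the Hausdorff dimensions of compact forward invariant sets on which $F$ is expanding. It is at most $\HD(J(F))$.

\begin{thmB}{\it (\underline{Zero area and full dimension}.)}
Let $F$ be a rational map that preserves the unit circle and restricts to a critical circle map on it. Assume that all critical points off the circle are attracted to attracting cycles. Then:
\begin{itemize}
\item[$(1)$] $J(F)$ has zero area;
\item[$(2)$] $\HD_{\rm hyp}(F)=\HD(J(F))=2$.
\end{itemize}
In particular, this holds for every map \eqref{blaschke} with irrational rotation number.
\end{thmB}

Julia sets of zero area and dimension two have been obtained before by repeated parabolic bifurcation \cite{Shi,Yang}. Theorem B includes periodic continued fractions, and we know of no earlier balanced example with stationary combinatorics. It parallels Sullivan's theorem on limit sets of degenerate Kleinian groups \cite{Sul}; see also \cite{BJ}.

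The proofs compare landing and escaping in the hyperbolic area
$$dm=\frac{dx\,dy}{y^2}.$$
For odd $\ell$, the map $z\mapsto z^\ell$ preserves $m$ once all $\ell$ preimages are counted. We deduce that $f$ carries asymptotically as much hyperbolic area into a deep level as out of it. Hence escaping bounds landing from above. On the other hand, a wild attractor forces escaping to vanish, as it does in \cite{AL08,DG}. Since our combinatorics are arbitrary, we prove this last step with the Lebesgue density theorem in place of the recursive inequality of those papers.

Hyperbolic area has recently been used in a different way, on punctured spheres, to exclude wandering domains \cite{Ye}. We do not rely on that method.

\section{Balance for critical circle maps: The construction}

We denote Lebesgue measure in the plane by $\lambda$, and write $|\cdot|$ for lengths and areas. Points are represented with $|x|\le1/2$, so $|z|$ is the distance to $0$. The positive constants $C,c$ and those implied by $\asymp$ do not depend on $n$, which is always large.

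Put $v=f(0)$. Near $0$ we have
$$f(z)=v+\kappa(z)^\ell,$$
where $\kappa$ is univalent and real on $\R$, with $\kappa(0)=0$ and $\kappa'(0)>0$. Fix $U=A_{r_0}$ with $r_0$ so small that $f$ is holomorphic near $\overline U$ and
\begin{equation}\label{power}
|f'(z)|\asymp|z|^{\ell-1},\qquad |f(z)-v|\asymp|z|^\ell\qquad\text{on }U .
\end{equation}
We also require that, for the lift of $f$, the distance from $f(z)$ to $f(a)$ is bounded below when $|y|<r_0$, $a\in\R$ and $|z-a|\ge1/8$.

\subsection{The balance identity}

\begin{prop}\label{balance}
There are $0<r_1\le r_0$ and a bounded function $g$ on $U$, with $y^{-2}-g\ge0$, that have the following properties.
\begin{itemize}
\item[(i)] For every $w\in A_{r_1}\setminus\T$,
$$\sum_{z\in U,\ f(z)=w}\frac{(\im z)^{-2}-g(z)}{|f'(z)|^2}=\frac1{(\im w)^2}.$$
\item[(ii)] Let $\beta$ be a Borel function vanishing outside $A_{r_1}$, with $\beta\circ f\in L^1(U,\lambda)$. If either $\beta$ or $1-\beta$ lies in $L^1(A_{r_1},m)$, then
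\begin{equation}\label{flux}
\int_U(\beta\circ f-\beta)\,dm=\int_U g\cdot\beta\circ f\,d\lambda .
\end{equation}
\end{itemize}
\end{prop}

Part (i) says that $m$ is invariant up to an error of finite mass. The case $1-\beta\in L^1$ of part (ii) says that no mass enters or leaves through the circle.

\begin{proof}
Since $\ell$ is odd, the numbers $2k$, $0\le k<\ell$, run through all residues modulo $\ell$. The identity $\prod_{k=0}^{\ell-1}\sin(\varphi+\pi k/\ell)=2^{1-\ell}\sin\ell\varphi$ therefore gives
\begin{equation}\label{product}
\prod_{z^\ell=w}|\im z|=2^{1-\ell}\,|\im w| .
\end{equation}

Let $D_0$ be a small round disk centered at $v$, and let $N_0\Subset U$ be the component of its preimage that contains $0$. Let $D_1$ be a thin neighborhood of an arc of $\T$ avoiding $v$, such that $\T\subset D_0\cup D_1$. Let $N_1\Subset U$ be the image of $D_1$ under the univalent extension of $(f|_\T)^{-1}$. Put $\kappa_0=\kappa$ and $\kappa_1=f$. If the domains are small enough, the functions
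$$H_j=\log\frac{\im\kappa_j(z)}{y}$$
are real-analytic near $\overline{N_j}$. For $w\in D_j\setminus\T$ we have
\begin{equation}\label{potential}
\sum_{z\in N_j,\ f(z)=w}\log|\im\kappa_j(z)|=\log|\im w|+\text{const}.
\end{equation}
This is \eqref{product} for $j=0$, and is trivial for $j=1$.

Choose smooth functions $\gamma_j\ge0$, compactly supported in $D_j$, with $\gamma_0+\gamma_1=1$ on some $A_{r_1}$. The functions $\Gamma_j=\one_{N_j}\cdot\gamma_j\circ f$ are smooth and compactly supported, and $\Gamma_0+\Gamma_1=1$ near $\T$. Set
$$g=(1-\Gamma_0-\Gamma_1)\,y^{-2}+\sum_j\Gamma_j\,\Delta H_j .$$
This function is bounded. Since $\Delta\log|y|=-y^{-2}$ off $\T$,
$$y^{-2}-g=\sum_j\Gamma_j\frac{|\kappa_j'|^2}{(\im\kappa_j)^2}\ge0 .$$
To obtain (i), take the Laplacian of \eqref{potential}, multiply by $\gamma_j(w)$ and add over $j$.

For $\beta\in L^1(m)$, formula \eqref{flux} follows from (i) by a change of variables. By linearity, it remains to check it for one smooth $\beta$ that is compactly supported in $A_{r_1}$ and equals $1$ near $\T$.

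Put $\tilde\beta_j=\Gamma_j\cdot\beta\circ f$ and $\tilde\beta=\tilde\beta_0+\tilde\beta_1$. On $N_j$ we have $\Delta\tilde\beta_j=|f'|^2\,(\Delta(\gamma_j\beta))\circ f$. So a change of variables and \eqref{potential} give
$$\int(\log|y|+H_j)\,\Delta\tilde\beta_j\,d\lambda=\int\log|y|\;\Delta(\gamma_j\beta)\,d\lambda .$$
Adding over $j$ and integrating the terms with $H_j$ by parts, we get
$$-\int\log|y|\;\Delta(\tilde\beta-\beta)\,d\lambda=\sum_j\int\Gamma_j\,\Delta H_j\cdot\beta\circ f\,d\lambda .$$
The function $\tilde\beta-\beta$ vanishes near $\T$, so the left side equals $\int(\tilde\beta-\beta)\,dm$. Adding $\int_U(1-\Gamma_0-\Gamma_1)\,\beta\circ f\,dm$ to both sides gives \eqref{flux}.
\end{proof}

For $z\in U$ with $f(z)\notin\T$, put
$$p(z)=\left(\frac{\im f(z)}{y\,|f'(z)|}\right)^2 .$$
Thus $1/p$ is the Jacobian of $f$ with respect to $m$. Proposition \ref{balance}(i) gives $(1-gy^2)p\le1$ when $f(z)\in A_{r_1}$. Since $p$ is bounded away from the circle, it follows that
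\begin{equation}\label{pupper}
\log p\le Cy^2\qquad\text{on }U\cap f^{-1}(A_{r_1}\setminus\T).
\end{equation}
As $z\to0$ we have $\sqrt p=(1+o(1))\,|\sin\ell\varphi|/(\ell|\sin\varphi|)$, where $\varphi=\arg\kappa(z)$. So for every $\sigma>0$ there is $\Lambda>1$ such that
\begin{equation}\label{sector}
p(z)\le\Lambda^{-1}\qquad\text{if $|y|\ge\sigma|z|$ and $z$ is close enough to $0$.}
\end{equation}

\subsection{A subinvariant measure}
We first record some consequences of the real bounds. For an atom $I$ put $\delta_I=\max_{x\in I}|x|$.

\begin{lem}\label{atoms}
There is $\alpha\in(0,1)$ such that for every $I\in\cP_n$:
\begin{itemize}
\item[$(1)$] $\delta_I\asymp|x|+s_n$ for $x\in I$, and $\delta_I\asymp|a|$ for each endpoint $a\ne0$ of $I$;
\item[$(2)$] $|I|\le C\delta_I^{1-\alpha}s_n^\alpha$;
\item[$(3)$] $|f(I)|\asymp\delta_I^{\ell-1}|I|$. In particular, adjacent atoms of $f(\cP_n)$ have comparable lengths.
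\end{itemize}
\end{lem}

\begin{proof}
The atoms $I_n$ and $I_{n+1}$ are adjacent, so $s_{n+1}\asymp s_n$ and (1) holds for them. Any other atom is separated from $0$ by one of these two, and also by one of its own neighbors. This gives (1). Part (3) follows from (1) and \eqref{power}.

Each atom of $\cP_j$ contains at least two atoms of $\cP_{j+2}$. By Theorem \ref{realbounds}(a), there is thus $\mu<1$ such that $|I|\le C\mu^{n-j}|I'|$ whenever $I\subset I'\in\cP_j$. Take the largest $j\le n$ with $I\subset J_j$, or a fixed initial $j$ if there is none. Then $\delta_I\asymp s_j$, so $|I|\le C\mu^{n-j}\delta_I$. Since $s_n\ge c^{\,n-j}s_j$, part (2) follows.
\end{proof}

Next we correct $m$ so that the error in Proposition \ref{balance} has a definite sign. The correction adapts a known device, that of making the Schwarzian derivative $Sf$ negative by a change of coordinate, see \cite{GSS} and \cite{FM1}.

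\begin{prop}\label{subinv}
There are $\eps>0$ and a positive continuous function $h$ on $\T$ such that the density $\rho=y^{-2}-h(x)$ satisfies $\rho\ge\frac12y^{-2}$ on $A_\eps$ and
\begin{equation}\label{sub}
\sum_{z\in A_\eps,\ f(z)=w}\frac{\rho(z)+1}{|f'(z)|^2}\le\rho(w)\qquad\text{for all }w\in A_\eps\setminus\T .
\end{equation}
\end{prop}

\begin{proof}
Near $0$ we have $Sf(x)\le-c/x^2$. In particular $Sf$ is bounded above. Put $L=2+\sup|g|+\max\{0,\sup Sf\}$.

\vspace{1mm}
\noindent{\bf Part I.} We construct a continuous function $h\ge L$ such that
\begin{equation}\label{cohom}
h(x)-f'(x)^2\,h(f(x))-\tfrac23Sf(x)\ge2\qquad\text{for }x\in\T\setminus\{0\}.
\end{equation}

For $x\in J_n$ let $\tau$ be its return time, $q_{n+1}$ or $q_n$. The intervals $f^k(I_n)$, $1\le k\le q_{n+1}$, and $f^k(I_{n+1})$, $1\le k\le q_n$, are the atoms of $f(\cP_n)$. Their lengths are at most $Cs_n^\alpha$ and add up to $1$. By Theorem \ref{realbounds}(b),
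\begin{equation}\label{return}
Df^\tau(x)\le C,\qquad \sum_{k=1}^{\tau}Df^k(x)^2\le Cs_n^{\alpha-2}.
\end{equation}

Both endpoints of $J_n$ return to the interior point $x_{q_n+q_{n+1}}$. So there is a closed interval $J'$ in the interior of $J_n$ such that the return map sends $J_n\setminus J'$ into $J'$. Choose a continuous $\xi:\T\to[0,1]$ that equals $0$ on $J'$ and $1$ outside $J_n$. Define
$$h(x)=L\sum_{k\ge0}Df^k(x)^2\prod_{0\le j<k}\xi(f^j(x)).$$
Every orbit enters $J'$ within a bounded time, so the sum is finite and $h$ is continuous. Also $h\ge L$ and $h=L+\xi\,(f')^2\,h\circ f$. Hence the left side of \eqref{cohom} equals
$$L-\tfrac23Sf-(1-\xi)\,(f')^2\,h\circ f .$$
Outside $J_n$ this is at least $2$. A point $x\in J_n$ lands in $J'$ at its first or second return, so \eqref{return} gives $f'(x)^2h(f(x))\le CLs_n^{\alpha-2}$. On the other hand, $-Sf(x)\ge cs_n^{-2}$ on $J_n$. Fixing $n$ large enough, we obtain \eqref{cohom}.

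\vspace{1mm}
\noindent{\bf Part II.} Choose $\delta>0$ such that $|f'(z)|^2\le1/\max h$ for $|z|<\delta$. Near a point of $\T\setminus\{0\}$, the function
$$\frac{|f'|^2}{(\im f)^2}-\frac1{y^2}=-\Delta\log\frac{\im f}{y}$$
is real-analytic. The expansion $\im f=f'(x)y-f'''(x)y^3/6+\dots$ shows that it equals $-\frac23Sf$ on $\T$. So $|f'|^2\rho\circ f-\rho$ extends continuously to $\T\setminus\{0\}$, where it is the left side of \eqref{cohom}.

Choose $\eps\le r_1$ so small that $\rho\ge\frac12y^{-2}$ on $A_\eps$, and that on $A_\eps\cap\{|z|\ge\delta\}$ the map $f$ is injective and $|f'|^2\rho\circ f\ge\rho+1$. Then \eqref{sub} holds if $w$ has no preimage in $A_\eps\cap\{|z|<\delta\}$.

Suppose that $w$ has such a preimage. Since $h\ge L$, we have $\rho+1\le y^{-2}-g-1$. By Proposition \ref{balance}(i) and the inequality $y^{-2}-g\ge0$, the left side of \eqref{sub} is at most
$$(\im w)^{-2}-\sum_{z\in A_\eps,\ f(z)=w}|f'(z)|^{-2}\le(\im w)^{-2}-\max h\le\rho(w).\qedhere$$
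\end{proof}

\subsection{The levels $V_n$ and the flux through them}
For an interval $I$, let $D(I)$ be the open round disk with diameter $I$. We define the $n$-th level and the set of points that cross its boundary in one step:
\begin{align*}
V_n&=\bigcup_{I\in\cP_n}D(f(I)),\qquad \beta_n=\one_{V_n},\\
E_n&=\{z\in U:\beta_n(f(z))\ne\beta_n(z)\}.
\end{align*}
Near $\T$, the complement of $V_n$ consists of finitely many cusps. So $m(U\setminus V_n)<\infty$, and $\log|y|$ is $m$-integrable on $U\setminus V_n$. Put
$$d_n(z)=\log\frac{|z|^2+s_n^2}{|y|\,s_n}.$$
This equals $\log(2\cosh d)$, where $d$ is the hyperbolic distance from $x+i|y|$ to $is_n$. In particular $d_n\ge\log2$.

The area $m(U\setminus V_n)$ grows with $n$. We show that the area of the crossing set $E_n$ stays bounded and is concentrated near the points $\pm is_n$.

\begin{prop}\label{levels}
For all large $n$:
\begin{itemize}
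\item[(i)] $|V_n|+|U\cap f^{-1}(V_n)|\le Cs_n^\alpha$;
\item[(ii)] $\left|\int_U(\beta_n\circ f-\beta_n)\,dm\right|\le Cs_n^\alpha$;
\item[(iii)] $\int_{E_n}d_n\,dm\le C$.
\end{itemize}
\end{prop}

The proof needs a lemma. Let $\vartheta_I(z)$ be the angle under which an interval $I\subset\R$ is seen from $z$. Thus $z\in D(I)$ if and only if $\vartheta_I(z)>\pi/2$. In the lemma, $f$ denotes the lift to the plane.

\begin{lem}\label{angles}
There is $\sigma_0>0$ such that for $|x|\le\frac12$, $0<|y|\le\sigma_0|x|$ and every interval $I\subset[-\frac34,\frac34]$,
\begin{equation}\label{angle}
|\vartheta_{f(I)}(f(z))-\vartheta_I(z)|\le C\,\frac{|y|}{|x|}\min\Big\{1,\frac{|I|}{|x|}\Big\}.
\end{equation}
\end{lem}

\begin{proof}
Put $Q(z,a)=(f(z)-f(a))/(z-a)$. Let $a\in[-\frac34,\frac34]$, and let $z$ lie in a thin double sector around $[-\frac34,\frac34]$ with vertex $0$. We claim that
$$|Q(z,a)|\asymp(|z|+|a|)^{\ell-1}.$$
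Near $(0,0)$, this follows from the factorization
$$Q(z,a)=\frac{\kappa(z)-\kappa(a)}{z-a}\prod_{j=1}^{\ell-1}\big(\kappa(z)-e^{2\pi ij/\ell}\kappa(a)\big),$$
because none of the lines $e^{2\pi ij/\ell}\R$ is the real line. Elsewhere it follows by continuity, since $Q>0$ at all other real pairs in this range.

The first derivatives of $Q$ are $O((|z|+|a|)^{\ell-2})$. Hence $\partial_z\log Q$ and $\partial_a\log Q$ are $O(1/|x|)$ on a disk of radius $c|x|$ around $x$. Since $\log Q$ is real for real $z$, Cauchy's estimate gives
$$|\arg Q|\le C|y|/|x|,\qquad |\partial_a\arg Q|\le C|y|/x^2 .$$
For $I=[a,b]$ we have $\vartheta_I(z)=|\arg\frac{z-b}{z-a}|$. So the left side of \eqref{angle} is at most $|\arg Q(z,b)-\arg Q(z,a)|$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{levels}]
The partitions $\cP_n$ and $f(\cP_n)$ agree outside $J_n$. The first cuts $J_n$ at $0$, and the second cuts it at $x_{q_n+q_{n+1}}$. By Lemma \ref{atoms}, each of these cuts produces two pieces of length $\asymp s_n$.

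\vspace{1mm}
\noindent{\bf Part I: Euclidean estimates.} Let $O_r=\{z\in U:r/2<|z|\le r\}$.

Suppose that $r\ge s_n$. If $D(I)$ meets $O_r$, or if $D(f(I))$ meets $f(O_r)$, then $\delta_I\le Cr$. By Lemma \ref{atoms}(2), the atoms with $\delta_I\le Cr$ satisfy $\sum|I|^2\le Cr^2(s_n/r)^\alpha$. Using Lemma \ref{atoms}(3) and \eqref{power} for the preimage, we get
\begin{equation}\label{outer}
|O_r\cap V_n|+|O_r\cap f^{-1}(V_n)|\le Cr^2(s_n/r)^\alpha .
\end{equation}
Summing over dyadic $r$ gives (i). Part (ii) follows from (i) and Proposition \ref{balance}(ii).

Now suppose that $r\le cs_n$ with $c$ small. The interval $J_{n+1}$ lies in one atom of $f(\cP_n)$, so $O_r\subset V_n$. Also, $V_n$ contains two disks of diameter $\asymp s_n^\ell$ that are tangent at $v$. The part of the disk $\{|w-v|\le Cr^\ell\}$ outside them has area at most $Cr^{3\ell}/s_n^\ell$. Hence
\begin{equation}\label{inner}
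|O_r\setminus f^{-1}(V_n)|\le Cr^2(r/s_n)^\ell .
\end{equation}

\vspace{1mm}
\noindent{\bf Part II: the sector.} Fix $\sigma\le\min\{\sigma_0,1/6\}$ so small that the right side of \eqref{angle} is at most $\pi/4$ when $|y|\le\sigma|x|$. Let $\Sigma=\{z\in U:|y|>\sigma|x|\}$. On $\Sigma\cap O_r$ we have $dm\le Cr^{-2}d\lambda$ and $d_n\le C+|\log(r/s_n)|$. By \eqref{outer} and \eqref{inner},
$$|E_n\cap O_r|\le Cr^2\min\{r/s_n,\,s_n/r\}^\alpha\qquad\text{for all }r.$$
Summing over dyadic $r$ gives $\int_{E_n\cap\Sigma}d_n\,dm\le C$.

\vspace{1mm}
\noindent{\bf Part III: near the circle.} On $U\setminus\Sigma$ write
$$\beta_n\circ f-\beta_n=\sum_{I\in\cP_n}\big(\one_{D(f(I))}\circ f-\one_{D(I)}\big)+\Big(\sum_{I\in\cP_n}\one_{D(I)}-\beta_n\Big).$$
The last bracket is supported in two ideal triangles and their reflections. The vertices of each triangle lie in $J_n$ at mutual distances $\asymp s_n$. After rescaling by $s_n$, such triangles form a compact family, so the integral of $d_n\,dm$ over them is bounded.

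Let $E(I)$ be the set of nonreal points of $U\setminus\Sigma$ where the term corresponding to $I=[a,b]$ is nonzero, and let $z\in E(I)$. By the choice of $U$, the interval $I$ is within distance $1/8$ of $z$. So Lemma \ref{angles} applies, and $|\vartheta_I(z)-\pi/2|$ is at most the right side of \eqref{angle}. In particular, it is at most $\pi/4$.

Since $|y|\,|I|=|z-a|\,|z-b|\sin\vartheta_I(z)$, the distance from $z$ to the nearer endpoint of $I$ is at most $3|y|\le|x|/2$. This endpoint is therefore nonzero, and $|z|\asymp|x|\asymp\delta_I$ by Lemma \ref{atoms}(1).

Introduce coordinates by $(z-a)/(b-z)=e^{\tau+i\varphi}$. Then $|\varphi|=\pi-\vartheta_I$ and $dm=d\tau\,d\varphi/\sin^2\varphi$. On $E(I)$ we have $|y|\asymp|I|e^{-|\tau|}$, and therefore
$$\Big||\varphi|-\frac\pi2\Big|\le Ce^{-|\tau|}\frac{|I|^2}{\delta_I^2},\qquad d_n\le C+|\tau|+\log\frac{\delta_I}{|I|}+\log\frac{\delta_I}{s_n}.$$
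Integrating and using Lemma \ref{atoms}(2), we obtain
$$\int_{E(I)}d_n\,dm\le C\frac{|I|^2}{\delta_I^2}\Big(C+\log\frac{\delta_I}{|I|}+\log\frac{\delta_I}{s_n}\Big)\le C\frac{|I|}{\delta_I}\Big(\frac{s_n}{\delta_I}\Big)^{\alpha/2}.$$
By Lemma \ref{atoms}(1), the sum over $I$ is at most
$$C\int_\R\frac{s_n^{\alpha/2}\,dx}{(|x|+s_n)^{1+\alpha/2}}\le C .$$
This proves (iii).
\end{proof}

\section{Non-existence of wild attractors}

Let $\eps$ and $\rho$ be as in Proposition \ref{subinv}, and put $A=A_\eps$. Define
$$Y=\{z:f^k(z)\in A\text{ for all }k\ge0\},\qquad \eta=|Y|,\qquad \zeta_n=m(E_n\setminus Y).$$
The number $\eta$ plays the role of the limiting landing probability. The number $\zeta_n$ measures the points that cross the boundary of the $n$-th level and do not stay in $A$.

The set $Y$ is forward invariant and symmetric about $\T$. By \eqref{sub}, every Borel function $\chi\ge0$ satisfies
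\begin{equation}\label{excess}
\int_Y\chi\circ f\,d\lambda+\int_Y\chi\circ f\cdot\rho\,d\lambda\le\int_Y\chi\rho\,d\lambda .
\end{equation}
Iterating this inequality for $\chi=\one_S$, we get
\begin{equation}\label{visits}
\sum_{k\ge1}|\{z\in Y:f^k(z)\in S\}|\le m(S)\qquad\text{for every Borel set }S\subset A .
\end{equation}

\subsection{Escaping bounds landing}

\begin{prop}\label{etazeta}
For all large $n$ we have $\eta\le\zeta_n+Cs_n^\alpha$.
\end{prop}

\begin{proof}
Apply \eqref{excess} to $\chi=1-\beta_n$, for which the right side is finite. This gives
$$\int_Y(1-\beta_n\circ f)\,d\lambda\le\int_Y(\beta_n\circ f-\beta_n)\,\rho\,d\lambda .$$
By Proposition \ref{levels}(i), the left side is at least $\eta-Cs_n^\alpha$. For the same reason, replacing $\rho\,d\lambda$ by $dm$ changes the right side by at most $Cs_n^\alpha$. Finally, by Proposition \ref{levels}(ii),
$$\int_Y(\beta_n\circ f-\beta_n)\,dm\le Cs_n^\alpha-\int_{U\setminus Y}(\beta_n\circ f-\beta_n)\,dm\le Cs_n^\alpha+\zeta_n .\qedhere$$
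\end{proof}

\subsection{A wild attractor would suppress escaping}

\begin{prop}\label{zetazero}
If $\eta>0$, then $\liminf_{n\to\infty}\zeta_n=0$.
\end{prop}

\begin{proof}
Put $K_n(R)=\{d_n\le R\}$. On this set $|z|\le e^Rs_n$ and $|y|\ge e^{-R}|z|$. By Proposition \ref{levels}(iii),
\begin{equation}\label{tight}
m(E_n\setminus K_n(R))\le C/R .
\end{equation}

\vspace{1mm}
\noindent{\bf Part I: choice of an orbit.} The sets $A\setminus A_r$ and $A\setminus V_n$ have finite $m$-measure. By \eqref{visits} and the Borel--Cantelli lemma, the orbit of almost every $z\in Y$ converges to $\T$ and eventually stays in each $V_n$. If $f(z)\notin V_n$, such an orbit meets $E_n$ at some time $k\ge1$.

Let $Y_n$ be the set of $z\in Y$ whose orbit meets $K_n(R)$. By Proposition \ref{levels}(i), \eqref{visits} and \eqref{tight},
$$|Y\setminus Y_n|\le Cs_n^\alpha+C/R .$$
Fix $R$ so large that $|Y_n|\ge\eta/2$ for all large $n$. Then the points that belong to infinitely many $Y_n$ form a set of positive area.

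Choose such a point $z_0$ which is a density point of $Y$, and whose orbit $z_k=f^k(z_0)$ converges to $\T$ without landing on it. Each $z_k$ is also a density point of $Y$. There are sequences $n_j\to\infty$ and $k_j\to\infty$ with $z_{k_j}\in K_{n_j}(R)$.

\vspace{1mm}
\noindent{\bf Part II: expansion.} The metric $\sqrt\rho\,|dz|$ lies between $1/\sqrt2$ and $1$ times the hyperbolic metric $|dz|/|y|$. By \eqref{sub}, $f$ does not decrease it at points of $A\cap f^{-1}(A\setminus\T)$. Since $\rho y^2\to1$ near $\T$, inequality \eqref{sector} shows that $f$ expands it by a definite factor at $z_{k_j}$ for all large $j$. Hence
\begin{equation}\label{expand}
|Df^k(z_0)|/|\im z_k|\to\infty .
\end{equation}

\vspace{1mm}
\noindent{\bf Part III: density.} Fix $L>0$, and let $B_k(L)$ be the hyperbolic disk of radius $L$ around $z_k$. Choose $k_0$ such that $B_k(2L+2)$ is an embedded disk compactly contained in $A$ for all $k\ge k_0$.

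For $k>k_0$, every radius of $B_k(L+1)$ can be lifted step by step along the orbit to a path starting at $z_{k_0}$. Indeed, each partial lift has hyperbolic length at most $\sqrt2(L+1)$. So it stays in a compact subset of $A\setminus\T$, where $f$ has no critical points. We obtain a univalent inverse branch $\psi_k$ of $f^{k-k_0}$ on $B_k(L+1)$, with $\psi_k(z_k)=z_{k_0}$.

By the Koebe distortion theorem, the distortion of $\psi_k$ on $B_k(L)$ is bounded in terms of $L$. By \eqref{expand}, the sets $\psi_k(B_k(L))$ shrink to $z_{k_0}$, and they have bounded shape. Since $z_{k_0}$ is a density point of $Y$ and $f(Y)\subset Y$, we conclude that
$$m(B_k(L)\setminus Y)\to0\qquad\text{as }k\to\infty .$$

Given $R'$, the set $K_{n_j}(R')$ is covered by $B_{k_j}(R+R')$ and its reflection. As $Y$ is symmetric, $m(K_{n_j}(R')\setminus Y)\to0$. By \eqref{tight}, $\limsup_j\zeta_{n_j}\le C/R'$. Since $R'$ is arbitrary, $\zeta_{n_j}\to0$.
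\end{proof}

\begin{proof}[Proof of Theorem A]
Propositions \ref{etazeta} and \ref{zetazero} together force $\eta=0$. An orbit converging to $\T$ eventually lies in $Y$, and preimages of null sets are null.
\end{proof}

\section{Julia sets of critical circle maps}

Let $F$ be as in Theorem B. After a rotation, the coordinate $e^{2\pi iz}$ identifies the unit circle with $\T$, and identifies $F$ near it with a critical circle map $f$.

The circle lies in $J(F)$. Otherwise, since all its orbits are dense, it would lie in the Fatou set. Equicontinuity would then keep a neighborhood of it inside $A_\eps$ forever, contrary to Theorem A. Therefore $P(F)=\T\cup P'$, where $P'$ is a countable compact subset of the Fatou set. We take $r_0$ so small that $\overline U$ and $f(\overline U)$ lie in an annulus $A_r$ whose closure misses $P'$.

\subsection{Zero area}
The critical point on the circle has multiplicity at most $\deg F-1$, so $F$ has other critical points. Hence it has an attracting cycle, and $J(F)\ne\widehat\C$. By Theorem \ref{lyubich}, almost every point of $J(F)$ converges to $\T$. Part (1) of Theorem B now follows from Theorem A.

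\subsection{A Poincar\'e series}
From now on we assume, for a contradiction, that $\HD_{\rm hyp}(F)<2$. We fix $t$ with $\HD_{\rm hyp}(F)<t<2$.

\begin{lem}\label{super}
There is a Borel function $\Phi:(U\cup f(U))\setminus\T\to\R$ such that $u=e^\Phi$ satisfies
\begin{equation}\label{superharm}
\sum_{z\in U,\ f(z)=w}p(z)^{t/2}\,u(z)\le u(w)\qquad\text{for }w\in A_{r_1}\setminus\T .
\end{equation}
Moreover, $|\Phi(z)|\le C(1+|\log|y||)$, and for $z\in U\setminus\T$,
\begin{equation}\label{harnack}
|\Phi(z)-\Phi(is_n)|\le C\,d_n(z).
\end{equation}
\end{lem}

\begin{proof}
The set $\Omega=\widehat\C\setminus P(F)$ has two components, one on each side of the circle. We have $F^{-1}(\Omega)\subset\Omega$, and $F:F^{-1}(\Omega)\to\Omega$ is a covering. Both components of $\Omega$ contain preimages of the circle, near the critical point. By the Schwarz lemma, $F$ expands the hyperbolic metric of $\Omega$ at every point of $F^{-1}(\Omega)$. The expansion is uniform on the intersection of $F^{-1}(\Omega)$ with any compact subset of $\Omega$.

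Choose a round disk $B$ centered at a point $a\in J(F)\cap\Omega$ of the unit disk, such that the concentric disk $4B$ lies in $\Omega$. For $S\subset\Omega$ and $w\in\Omega$ put
$$G_S(w)=\sum_{k\ge0}\ \sum_{z\in S,\ F^k(z)=w}|DF^k(z)|^{-t},\qquad G=G_B,$$
with derivatives taken in the spherical metric. Clearly
\begin{equation}\label{Gsuper}
G(w)\ge\sum_{F(z)=w}|DF(z)|^{-t}\,G(z).
\end{equation}

\vspace{1mm}
\noindent{\bf Part I: Harnack inequality.} No point of $\Omega$ is exceptional. So every point of $\Omega$ has a neighborhood that some inverse branch of an iterate maps into $B$. It follows that $G>0$, and that $G_S\le C_SG$ for every compact $S\subset\Omega$. The map $F$ commutes with the reflection $w\mapsto w^*$ in the circle. Hence $G(w^*)=G_{B^*}(w)\le CG(w)$.

Let $D\subset\Omega$ be simply connected, and let $w,w'\in D$ be at distance at most $1$ in the hyperbolic metric of $D$. Every inverse branch $\psi$ of an iterate is univalent on $D$ and takes values in a hemisphere. By the Koebe theorem, $|D\psi(w)|\asymp|D\psi(w')|$. If $\psi(w)\in B$, then $\psi(w')$ lies in the closed unit neighborhood $S$ of $\overline B$ in the hyperbolic metric of $\Omega$. Therefore
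\begin{equation}\label{Gharnack}
G(w)\le CG_S(w')\le C'G(w').
\end{equation}

\vspace{1mm}
\noindent{\bf Part II: convergence.} This step is a standard argument, as in \cite{BJ,AL08}. For $j\ge0$, consider the inverse branches $\psi$ of iterates on $4B$ such that $\psi(a)\in B$ and the hyperbolic derivative of $\psi$ at $a$ lies in $(2^{-j-1},2^{-j}]$. Let $M_j$ be their number. By the Koebe theorem, the sets $\psi(\overline{2B})$ have diameter $\asymp2^{-j}$ and area $\asymp4^{-j}$.

These sets have bounded overlap. Indeed, the branches whose images contain a point $z$ correspond to distinct times $k$ at which $F^k(z)\in\overline{2B}$ and the hyperbolic derivative of $F^k$ at $z$ is $\asymp2^j$. That derivative grows by a definite factor after each visit to $\overline{2B}$, so there are boundedly many such times.

Hence $M_j$ is finite, and each of these sets meets boundedly many of the others. We may thus select at least $cM_j$ branches for which the sets $\psi(\overline{2B})$ are disjoint. For large $j$ they are contractions of $\overline{2B}$ into $2B$, and they satisfy $|\psi(z)-\psi(z')|\ge c2^{-j}|z-z'|$. Their limit set has dimension at least $\log(cM_j)/\log(2^j/c)$. Its forward orbit under $F$ is a compact expanding set, so
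$$M_j\le C\,2^{\,j\HD_{\rm hyp}(F)} .$$
Consequently $G(a)\le C\sum_jM_j2^{-jt}<\infty$. By \eqref{Gharnack} and reflection, $G$ is finite on all of $\Omega$.

\vspace{1mm}
\noindent{\bf Part III.} Write the spherical metric as $\nu(z)|dz|$ in the coordinate $z$, and put $u=(|y|\,\nu)^t\,G$. Then \eqref{Gsuper} gives \eqref{superharm}. By Part I, $\Phi=\log u$ changes by a bounded amount under reflection, and also along a path of hyperbolic length $1$ in $A_r\setminus\T$. This gives the bound on $|\Phi|$. It also gives \eqref{harnack}, because $x+i|y|$ can be joined to $is_n$ in $U\setminus\T$ by a path of hyperbolic length at most $d_n(z)+C$.
\end{proof}

\subsection{Dimension two}
We show that the function in Lemma \ref{super} cannot exist. Fix $w\in A_{r_1}\setminus\T$. For each preimage $z\in U$ of $w$, put $\hat p(z)=p(z)^{t/2}u(z)/u(w)$. By \eqref{superharm}, $\sum\hat p\le1$. Summing the inequality $p\log(\hat p/p)\le\hat p-p$ over these preimages gives
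$$\Big(1-\frac t2\Big)\sum p\log\frac1p\le1-\sum p+\sum p(z)\big(\Phi(w)-\Phi(z)\big).$$

Let $\chi_n$ be the indicator function of $A_{r_1}\setminus V_n$. Multiply by $\chi_n(w)$ and integrate with respect to $m$. Since $p(z)\,dm(w)=dm(z)$, we obtain
\begin{multline}\label{entropy}
\Big(1-\frac t2\Big)\int_U\chi_n\circ f\cdot\log\frac1p\,dm\le\int_U(\chi_n-\chi_n\circ f)\,dm\\
+\int_U\big((\chi_n\Phi)\circ f-\chi_n\Phi\big)\,dm+\int_U(\chi_n-\chi_n\circ f)\,\Phi\,dm .
\end{multline}
The left side is well defined by \eqref{pupper}. On the right side, $\chi_n$ and $\chi_n\Phi$ are $m$-integrable, and the estimates below show that all the integrals converge absolutely.

\vspace{1mm}
\noindent $1)$ {\it The right side of \eqref{entropy} is bounded in $n$.} The function $\log|\im f|$ is integrable on $U$, so $\Phi\circ f\in L^1(U,\lambda)$. By Proposition \ref{balance}(ii), the first two integrals are bounded. In the third, write
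$$\chi_n-\chi_n\circ f=(\one_{A_{r_1}}-\one_{A_{r_1}}\circ f)+(\beta_n\circ f-\beta_n).$$
The first bracket vanishes near $\T$, so it contributes a finite constant. By \eqref{harnack} and Proposition \ref{levels}, the second contributes at most
$$C\int_{E_n}d_n\,dm+|\Phi(is_n)|\,\Big|\int_U(\beta_n\circ f-\beta_n)\,dm\Big|\le C+Cs_n^\alpha\log\frac1{s_n}\le C .$$

\vspace{1mm}
\noindent $2)$ {\it The left side of \eqref{entropy} tends to infinity.} By \eqref{pupper}, the negative part of $\log(1/p)$ contributes a bounded amount. By \eqref{sector}, $\log(1/p)\ge\log\Lambda>0$ on the part of the sector $\{|y|\ge|x|\}$ close to $0$. This set has infinite $m$-measure, and $\chi_n\circ f\to1$ almost everywhere on it. Since $t<2$, Fatou's lemma gives the claim.

\vspace{1mm}
This contradiction shows that $\HD_{\rm hyp}(F)=2$, and completes the proof of Theorem B.\qed

\section{Open problems}

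The proof of Proposition \ref{balance} works for any number of critical points on the circle. Our later arguments use that the flux through each level is concentrated near a single one.

\begin{problem}
Do Theorems A and B hold for analytic circle homeomorphisms with several critical points?
\end{problem}

Identity \eqref{product} depends on the reflection symmetry. It has no evident analogue for the invariant quasicircles of \cite{Lim}, whose inner and outer criticalities may differ.

\begin{problem}
When these criticalities differ, is the Julia set still balanced? Can it have positive area?
\end{problem}

Our proof of Theorem A gives no rate. The analogy with a random walk without drift suggests one.

\begin{problem}
For rotation numbers of bounded type, is the area of the set of points that reach $V_n$ before leaving $A_\eps$ comparable to $1/n$?
\end{problem}

\end{document}
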